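\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title[Geodesic hierarchies and perfect Morse functions]{Hyperbolic 4-manifolds with a geodesic hierarchy virtually have perfect circle-valued Morse functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a finite-volume hyperbolic 4-manifold can be cut into polytopes and cusps by a sequence of compact totally geodesic hypersurfaces, then it has a finite cover with a perfect circle-valued Morse function. This applies to every compact manifold assembled from arithmetic pieces, such as the non-arithmetic ones of Gromov -- Piatetski-Shapiro and Agol.

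We also show that the (compact or cusped) hyperbolic 4-manifolds of volume at most $V$ that carry such a function form at least $V^{cV}$ commensurability classes. This is optimal up to the value of $c$.
\end{abstract}

\maketitle

\section*{Introduction}

By the work of Agol and Wise \cite{A,W}, fibering over the circle is, up to finite covers, a property shared by all finite-volume hyperbolic 3-manifolds. A finite-volume hyperbolic 4-manifold $M$ has $\chi(M)>0$ and cannot fiber. The closest substitute is a \emph{perfect circle-valued Morse function}: a Morse function $f\colon M\to S^1$ whose critical points all have index 2, so that there are only $\chi(M)$ of them. If $M$ has cusps, we truncate them and require $f$ to restrict to a fibration on the boundary.

Battista and Martelli \cite{BM}, building on \cite{JNW}, constructed some compact and cusped examples. They asked the following question, in fact in every dimension.

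\begin{quest}\label{q}
Is every finite-volume hyperbolic 4-manifold finitely covered by one with a perfect circle-valued Morse function?
\end{quest}

Their examples are tessellated by right-angled polytopes and lie in two commensurability classes, both arithmetic. Later work produced examples in dimensions 5, 6 and 7 \cite{IMM,IM,Guo}. On the algebraic side, Kielak's theorem \cite{K} shows that if $\pi_1(M)$ is virtually RFRS, then it virtually maps onto $\Z$ with finitely generated kernel. This is necessary for a positive answer. However, in dimension four an algebraic cancellation of handles need not be realised geometrically.

We answer Question \ref{q} for a geodesic analogue of Haken manifolds, compare \cite{FR}. A \emph{geodesic hierarchy} for an orientable $M$ is a sequence
$$M=M_0,\ M_1,\ \ldots,\ M_r$$
where $M_i$ is obtained by cutting $M_{i-1}$ along a compact, connected, orientable, properly embedded, totally geodesic hypersurface, called a \emph{wall}. We require each component of $M_r$ to be a compact polytope or a product neighbourhood of a cusp. A wall may end on the previous walls, and need not extend to a closed hypersurface of $M$.

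\begin{teo}\label{main}
Every finite-volume hyperbolic 4-manifold with a geodesic hierarchy has a finite cover with a perfect circle-valued Morse function.
\end{teo}

To describe some examples, take a hyperbolic 4-manifold that is either arithmetic (compact or cusped), or compact and commensurable with a reflection orbifold. Cut it along a possibly empty family of disjoint compact embedded totally geodesic hypersurfaces. We call each resulting component a \emph{piece}.

\begin{cor}\label{pieces}
Every hyperbolic 4-manifold obtained by gluing finitely many pieces along isometries of their boundaries has a finite cover with a perfect circle-valued Morse function.
\end{cor}

This covers the compact non-arithmetic manifolds of Gromov -- Piatetski-Shapiro \cite{GPS}, Raimbault \cite{Ra} and Gelander -- Levit \cite{GL}, and those with short geodesics of Agol \cite{A3} and Belolipetsky -- Thomson \cite{BT}. Taking cyclic covers as in \cite[Corollary 3]{BM}, we find in each of these commensurability classes infinitely many manifolds with bounded numbers of 1- and 3-handles.

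The functions can be constructed separately on the pieces and then glued. This leads to a count that involves no further covers.

\begin{teo}\label{count}
There is a $c>0$ such that, for all large $V$, there are at least $V^{cV}$ pairwise incommensurable compact hyperbolic 4-manifolds of volume at most $V$ with a perfect circle-valued Morse function. The same holds for cusped manifolds.
\end{teo}

The total number of hyperbolic 4-manifolds of volume at most $V$ is bounded by $V^{CV}$ \cite{BGLM}, so only the constant can be improved.

\subsection*{Summary of the paper}
Okun and Schreve \cite{OS} used hierarchies to kill $\ell^2$-homology above the middle dimension. A geometric version of their idea eliminates the critical points of index 3. The difficulty is to eliminate those of index 1 at the same time.

In Section \ref{construction} we prove a topological criterion for this, Theorem \ref{absorb}. Suppose that the 3-handles can be cancelled for both $\varphi$ and $-\varphi$, where $\varphi$ is the class of the desired function. We use a handlebody that is Heegaard in two different levels, as in the trisections of Gay -- Kirby \cite{GK}, to turn the cancellation for $-\varphi$ into a cancellation of some of the 1-handles. The remaining ones are removed by handle slides in a cyclic cover, taken along a second class $\psi$. The bookkeeping uses matchings in the spirit of Forman \cite{Fo}.

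In Section \ref{manifolds} we verify the criterion in a finite cover. To do so we replace most closed walls with bent walls that have boundary, and we obtain $\varphi$ and $\psi$ from Kielak's theorem. We then prove Corollary \ref{pieces} and Theorem \ref{count}. Section \ref{questions} describes what remains open.

\section{The construction}\label{construction}

We pass freely between the smooth and PL categories, which are equivalent in dimension at most four.

\subsection{Matchings}
Let $X$ be a compact manifold with $\partial X=\partial_-X\sqcup\partial_+X$, where $\partial_-X$ is empty unless otherwise stated. A handle decomposition is given by a Morse function $h$, minimal on $\partial_-X$ and maximal on $\partial_+X$, with a descending gradient-like Morse--Smale flow. We identify handles and critical points.

An \emph{arrow} $p\to q$ is a flow line from a $(k+1)$-handle to a $k$-handle, that is, an intersection point of an attaching sphere and a belt sphere. A \emph{matching} is a set of arrows with pairwise distinct endpoints. Its \emph{graph} has a vertex for each matched arrow, and an edge from $p\to q$ to $p'\to q'$ for each unmatched arrow $p\to q'$. A directed cycle defines a loop in $X$, which follows unmatched arrows forwards and matched ones backwards.

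Fix $\varphi\in H^1(X;\Z)$. A matching is \emph{descending} if $\varphi$ is negative on all these loops. When $\dim X=4$, it is \emph{complete} if it is descending and all the unmatched handles have index 2. We say that $\varphi$ \emph{fibers} a manifold if it is represented there by a fibration over $S^1$. These properties lift to finite covers.

\begin{lemma}\label{cancel}
Given a descending matching, every fibration of $\partial X$ in the class $\varphi$ extends to a Morse function $X\to S^1$ in the class $\varphi$ whose critical points are the unmatched handles, with the same indices.
\end{lemma}
\begin{proof}
We use Morse's cancellation theorem in the following local form \cite{La}. Suppose that two critical points $p,q$ of $f$ are joined by a single transverse flow line, and that all the other flow lines from $p$ reach the level $f(q)-\varepsilon$. Then $p$ and $q$ can be cancelled by modifying $f$ in any neighbourhood of the closure of $W^u(p)\cap\{f\geq f(q)-\varepsilon\}$.

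Rearrange the critical values, keeping the flow, so that $h=-1$ on $\partial_-X$ and $h=5$ on $\partial_+X$. Give a $k$-handle the value $k-\frac13$, $k$ or $k+\frac13$, according as it is matched with a $(k-1)$-handle, unmatched, or matched with a $(k+1)$-handle.

Extend the given fibration to a map $\theta\colon X\to\R/\Z$ in the class $\varphi$ that is constant near each critical point and each matched arrow. If all the directed cycles of a finite weighted graph are negative, the weights become negative after adding a coboundary. Hence we may assume that the real lift of $\theta$ decreases along every edge of the graph of the matching.

Along the flow we have $|d\theta|\leq C_0|dh|$ for some $C_0$. For a large integer $C$, the function $f=\theta+Ch$ therefore has the same critical points as $h$, and the flow is gradient-like for it. Lift $f$ to the infinite cyclic cover and let $p\to q$ be a matched arrow. Any other critical point, or boundary point, reached from $p$ by a broken flow line has smaller $f$ than $q$. Indeed, either it is reached by an edge of the graph, so $h$ is the same and $\theta$ is smaller, or $h$ is smaller by at least $\frac13$ while $\theta$ differs by at most $6C_0$.

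The cancellation theorem thus applies for small $\varepsilon$. The compact set in its statement lies in $W^u(p)\cup W^u(q)$. These sets embed disjointly in $X$, so we can cancel all the pairs at once.
\end{proof}

\begin{example}\label{fibered}
Let $\varphi$ fiber a closed connected orientable 3-manifold $Z$, and let $F$ be a connected component of a fiber. Decompose $F$ with one 0-handle and one 2-handle, both fixed by the monodromy. Every handle $e$ of $F$ gives a handle $e$ of a thickened fiber, and a handle $e\times I$ of the next index in its complement.

Match $e\times I$ with $e$ through its upper end. All the other arrows from $e\times I$ to the thickened fiber pass through its lower end, so the matching is descending. It covers all the handles. We denote by $t$ the 1-handle matched with the 0-handle.
\end{example}

\subsection{The criterion}
A handle decomposition of an $n$-manifold is \emph{two-sided} if it has no $n$-handles and, for each of $\varphi$ and $-\varphi$, there is a descending matching that matches every $(n-1)$-handle with an $(n-2)$-handle. For instance, $Z\times I$ has a two-sided decomposition in Example \ref{fibered}: the 3-handle has exactly two arrows to the 2-handle of the fiber, and we use one for each sign.

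\begin{teo}\label{absorb}
Let $X=W\cup P$ be a compact orientable 4-manifold, with $\partial_-W=\partial X$ and $W\cap P=\partial_+W=\partial_-P=\partial P$. Let $\varphi,\psi\in H^1(X;\Z)$. Suppose that:
\begin{enumerate}
\item $\varphi$ fibers $\partial W$, and every component of $\partial_+W$ contains a loop $s$ with $\varphi(s)=0\neq\psi(s)$;
\item $W$ has a two-sided decomposition;
\item $P$ has a decomposition with no 0-handles and with a complete matching, and every component of $P$ has $\chi>0$.
\end{enumerate}
Then, for some $n$, the $n$-fold cyclic cover $X_n$ determined by $\psi$ has a handle decomposition with a complete matching for the pull-back of $\varphi$.
\end{teo}

The rest of this section proves the theorem.

\subsection{A normal form}
Given a decomposition of $W$ ordered by index, let $Y$ be the level between the 2- and 3-handles. Let $\cS\subset Y$ be the union of the attaching spheres of the 3-handles. The flow identifies $Y\setminus\cS$ with a subset of $\partial_+W$.

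\begin{lemma}\label{normal}
There is a decomposition of $W$, without 4-handles, with a descending matching that has the following properties.
\begin{itemize}
\item[(a)] The unmatched handles of index $\neq2$ form a set $\cY$ of 1-handles. To the $y\in\cY$ we can assign distinct unmatched 2-handles $l_y$, each in the same component of $W$ as $y$.
\item[(b)] There are disjoint discs $\Delta_y\subset Y\setminus\cS$, for $y\in\cY$, such that the matching remains descending if we formally add a 2-handle along each $\partial\Delta_y$ and match it with $y$.
\item[(c)] Every component $Z$ of $\partial_+W$ has a Heegaard handlebody $H_Z\subset Y\setminus\cS$ that misses the belt circles and the interiors of the discs $\Delta_y$. It meets the ascending manifolds of the 1-handles in meridian discs that cut it into a ball. One of these belongs to a 1-handle $t$ that is matched with a 0-handle, and $\varphi$ is non-zero on the dual loop. The others belong to handles in $\cY$. Every $\partial\Delta_y$ lies in some $\partial H_Z$.
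\end{itemize}
\end{lemma}
\begin{proof}
We may suppose that $W$ is connected. Start with a two-sided decomposition. For a 3-handle $z$, let $S_z$ be its attaching sphere and $p_z^\pm$ its partner for $\pm\varphi$.

For each component $T$ of $\partial_-W$, let $G_T\subset T$ be the union of the 0- and 1-handles of Example \ref{fibered}. After an isotopy, the descending manifolds of the 1- and 2-handles of $W$ meet $T$ inside $G_T$. The part of $W$ below $Y$ is then built as follows. Take a connected 4-dimensional 1-handlebody $U$ and attach the 2-handles along a link in $Y_0=\partial U$. Then join a copy of each $G_T$ in $Y_0$, disjoint from the link, to the collar of $T$ by a product $G_T\times I$.

Let $E_0\subset Y_0$ be the exterior of the link and of the $G_T$. It is also a submanifold of $Y$, and its complement in either level is a union of handlebodies. We may assume that $\cS$ meets these handlebodies in discs, so that each $S_z\cap E_0$ is connected.

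Let $\mu_z\subset\partial E_0$ be a meridian of the attaching circle of $p_z^-$. It bounds a meridian disc $d_z$ in $Y_0$. In $Y$ it is parallel to the belt circle of $p_z^-$, and it crosses $\cS$ exactly as that circle does.

\smallskip
\emph{A common handlebody.} Triangulate $E_0$ so that the $\mu_z$ and $\cS\cap E_0$ are subcomplexes. Push the 1-skeleton $\Theta$ slightly into the interior, along a collar in which $\cS$ is a product. Its regular neighbourhood is a Heegaard handlebody in both $Y_0$ and $Y$. Choose a maximal tree in each $\Theta\cap S_z$, and isotope the other edges of $\Theta\cap S_z$ off $S_z$. Now a regular neighbourhood $H$ of $\Theta$ meets each $S_z$ in a single disc. Surgery on $\cS$ therefore induces a Heegaard splitting of each component $Z$ of $\partial_+W$.

The curves $\mu_z$ are disjoint cycles of $\Theta$, so the discs $d_z$ are simultaneous destabilisations of $H$ in $Y_0$. Stabilise $H$ many times in each component of $Y\setminus\cS$, inside small balls in $E_0$. By the Reidemeister--Singer theorem we obtain two properties.
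\begin{itemize}
\item We have $U=H_0\times I$, where $H_0=H_0\times\{0\}\subset Y_0$ is the union of $H$ and some thickened discs, which include the $d_z$.
\item The splitting of each $Z$ is a stabilisation of the one in Example \ref{fibered}.
\end{itemize}

\smallskip
\emph{The new handles.} By the first property, $U$ is obtained by attaching 2-handles to $H\times I$. Let $b_z$ be the one corresponding to $d_z$. Its attaching circle lies in $\partial H\times\{\frac12\}$ and is parallel to $\mu_z$.

The second property gives in each $Z$ a system of meridian discs: one for $t$, one for each 1-handle of the fiber, and one for each stabilisation. Each disc $y$ of the last two kinds is matched with a disc $\Delta_y$ of the opposite handlebody, and this matching is descending. Isotope all these discs off the balls that cap $\cS$.

The meridian discs, together with the discs $x_z=H\cap S_z$, cut $H$ into one ball for each $Z$. They define the 0- and 1-handles of $H\times I$, and we name the 1-handles like their discs. We let $\cY$ be the set of all the $y$, and $H_Z$ the part of $H$ in $Z$, pushed off $\cS$. Property (c) holds.

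Finally, $G_T\times I$ consists of a 1-handle $u_T$ and some 2-handles. The 2-handle arising from the loop $t$ of $G_T$ has two arrows to $u_T$, which form a loop with $\varphi\neq0$. We match the arrow that makes this cycle negative.

\smallskip
\emph{The matching.} We also match each $t$ with its 0-handle, $z$ with $p_z^+$, and $b_z$ with $x_z$. For the last pair we use the crossing that matched $z$ with $p_z^-$.

Any other crossing of $\mu_z$ with a sphere $S_{z'}$ gave an edge from $z'$ to $z$ in the graph for $-\varphi$, and now gives an edge from $x_z$ to $x_{z'}$. The graph on the $x_z$ is thus the reverse of the graph for $-\varphi$, so $\varphi$ is negative on its cycles. The handles $b_z$ have no arrows to the $u_T$, and the formal handles have none to the $u_T$ or the $x_z$. Hence no cycle mixes these three kinds of 1-handles. The arrows from the 3-handles to the $p_z^+$ are unchanged. This proves (b).

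It remains to count the unmatched 2-handles: there are $|\cY|+\chi(W)$ of them. Use homology with coefficients in $\Q(\tau)$, twisted by $\varphi$. The minor of $\partial_3$ on the handles $p_z^+$ is non-zero, because the matching gives its unique extremal term. So $H_3(W,\partial_-W)=0$. Every component of $\partial W$ is acyclic, since it is fibered. By duality the homology of $W$ is concentrated in degree 2, and $\chi(W)\geq0$. This proves (a).
\end{proof}

\subsection{The slides}
A 2-handle that is slid across $\Delta_y$ acquires the arrows of the formal handle, and can then be matched with $y$. The slide also creates other arrows, both to 1-handles and from 3-handles. We now choose the slides so that these do no harm.

\subsubsection{Preparation}
After an isotopy, the descending manifolds of the 1- and 2-handles of $P$ meet $\partial_+W$ in the interiors of the $H_Z$. Order all the handles of $X$ by index. The discs $\Delta_y$ and the spheres $\cS$ persist in the level above the 2-handles. There are no arrows from $W$ to $P$, so the union of the two matchings is descending, also with the formal handles.

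The region between the levels just below and just above the 2-handles is the union of a product $E\times I$ and of disjoint thin flow-invariant balls, one around each 2-handle. We call these balls \emph{columns}. The discs $\Delta_y$ and the spheres $\cS$ meet only columns of $W$, in small discs transverse to the belt circles.

For each $Z$, choose a basepoint $v_Z\in H_Z$ and two loops in $H_Z$ based there. The loop $t_Z$ crosses only the meridian disc of $t$ and has $\varphi(t_Z)>0$. The loop $s_Z$ has $\varphi(s_Z)=0\neq\psi(s_Z)$. The component of $P$ adjacent to $Z$ has $\chi>0$, so it contains an unmatched 2-handle $q_Z$. We choose the following arcs in $E$, where $\partial\Delta_y\subset\partial H_Z$:
\begin{itemize}
\item $a_Z$, from the column of $q_Z$ to $v_Z$, missing all the $\Delta_y$ and $\cS$;
\item $a_y$, from the column of $l_y$ to $v_Z$, missing all the $\Delta_{y'}$ and the 1-handles of $P$;
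\item $c_y\subset H_Z$, from $v_Z$ to $\partial\Delta_y$, missing the meridian discs.
\end{itemize}
These exist because disjoint discs do not separate a 3-manifold, and because the 1-handles of a component of $P$ connect all its boundary components.

On the $\Z^2$-cover defined by $(\varphi,\psi)$, fix an equivariant map to $\R^2$. We call its coordinates \emph{height} and \emph{position}. Label the lifts of $\Delta_y$ equivariantly as $\Delta_y(u,i)$, with $(u,i)\in\Z^2$. Let $l_y(u,i)$ and $q_y(u,i)$ be the lifts of $l_y$ and $q_Z$ joined to it by lifts of $a_yc_y$ and $a_Zc_y$.

Let $e>0$ be a common multiple of the numbers $\varphi(t_Z)\psi(s_Z)$. Two lifts of $v_Z$ that differ by an element of $e\Z^2$ are joined by a lift of
$$t_Z^{-a}\,s_Z^{\,b}\,t_Z^{\,a'},$$
where $b$ and $a-a'$ are determined and $a$ is as large as we like. We call this path a \emph{detour}. It misses $\cS$, and it crosses meridian discs other than that of $t$ only at heights as low as we like.

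\subsubsection{The choice of the slides}
Set $K=3|\cY|+4$. We will choose large numbers $D,R,L$, in this order, with $D$ and $R$ divisible by $e$. The notation $O(1)$ indicates a bound independent of them.

Let $n=KR$. In $X_n$ the lifts of a disc, or of a 2-handle of $W$, are labelled by $i\in\{0,\ldots,n-1\}$, and $i$ is their position modulo $n$ up to $O(1)$. The labels with $jR\leq i<(j+1)R$ form the \emph{block} $j$. We put all the lifts of the 2-handles of $P$ in an additional block $K$. Heights are measured in the infinite cyclic cover of $X_n$ defined by $\varphi$.

We assign to the disc $\Delta_y(0,i)$ a \emph{sliding handle} and an arc from that handle to the disc, and project them to $X_n$.
\begin{itemize}
\item If $i$ is in one of the blocks $1,\ldots,K-3$, the handle is $l_y(D,i+2R)$. The arc follows $a_y$, then a detour, then $c_y$.
\item If $i$ is in one of the blocks $0,K-2,K-1$, the handle is $q_y(u,i')$, with $u<-L$ and $(u,i'-i)\in e\Z^2$. The arc follows $a_Z$, then a detour, then $c_y$.
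\end{itemize}
Since $K\geq3|\cY|$, we can choose the $i'$ so that distinct discs of $X_n$ get distinct handles. We choose the detours to cross the discs of $\cY$ only below height $-L$. By general position the arcs are disjoint and embedded in the preimage of $E$.

Order the 2-handles of $X_n$ by blocks, with block 0 at the bottom. The \emph{level} of a disc is the regular level just below the block of its sliding handle. For large $R$, a disc in block $j$ meets only columns in the blocks $j-1,j,j+1$ modulo $K$. These handles all lie below its level, so the disc flows down to a disc in its level.

In that level, extend the arc to the attaching circle of the sliding handle, and let $\Omega$ be a thin ball around the union of the arc and the disc. Modify the flow by a generic isotopy supported in $\Omega$, which takes the attaching circle to its band sum with the boundary of the disc.

The balls $\Omega$ have disjoint traces in $E$. Moreover, among the handles above its level, a ball meets only the column of its own sliding handle. Hence each new attaching circle flows down without meeting another ball, and the other attaching circles meet no ball at all.

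A sliding handle therefore has its old arrows, those of the formal handle, and two more for each crossing of its arc with the belt sphere of a 1-handle. We match it with $y$, using the arrow that matched the formal handle. Now only 2-handles are unmatched. We must check that the matching is descending, and only the graphs in indices $(3,2)$ and $(2,1)$ have changed.

\subsubsection{The 3-handles}
The arrows from the 3-handles of $P$ to its matched 2-handles are unchanged, and there are still no arrows from the 3-handles of $W$ to the 2-handles of $P$. So we need only consider the pairs $z\to p_z^+$ in $W$. The old arrows to the handles $p_z^+$ miss the balls, because the discs miss $\cS$. In particular the matched arrows survive.

A new arrow from $z$ to $p=p^+_{z'}$ passes through balls $\Omega_1,\ldots,\Omega_r$ in decreasing levels, so $r\leq K$. Lift it to the infinite cyclic cover, and let $\eta_j$ be the height of the disc in $\Omega_j$.

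The sphere $S_z$ can enter $\Omega_1$ only near an arc $a_y$ or in the column of a handle $l_y$. Thus $z$ has height $\eta_1+D+O(1)$.

The passage from $\Omega_j$ to $\Omega_{j+1}$ takes place in a column met by both balls. This is not the column of the sliding handle of $\Omega_j$, which no lower ball meets. It is therefore met by the disc of $\Omega_j$, and has height $\eta_j+O(1)$. It is also either met by the disc of $\Omega_{j+1}$, or it is the column of the sliding handle of $\Omega_{j+1}$. So its height is at least $\eta_{j+1}-O(1)$, and $\eta_{j+1}\leq\eta_j+O(1)$.

Finally, the disc of $\Omega_r$ meets the column of $p$, so $p$ has height $\eta_r+O(1)$. We conclude that every new edge lowers the height by at least $D-O(1)$. A path of old edges raises it by at most $O(1)$, since it projects to a fixed finite graph whose cycles are negative. For large $D$ all the cycles are negative.

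\subsubsection{The 1-handles}
We identify a vertex of the graph with its 1-handle. There are three kinds of edges.
\begin{itemize}
\item \emph{Short} edges are the lifts of the edges in $X$, including those of the formal handles. Each changes the position by $O(1)$. A path of $r$ short edges lowers the height by at least $\delta r-O(1)$, for some fixed $\delta>0$.
\item \emph{Long} edges come from the old arrows of a handle $l_y$ or from an arc $a_y$. They start in the blocks $1,\ldots,K-3$. They increase the height by $D+O(1)$ and the position by $2R+O(1)$.
\item \emph{Deep} edges come from a detour, an arc $a_Z$, or the old arrows of a handle $q_Z$. They lower the height by at least $L-O(1)$.
\end{itemize}
Crossings with $t$ give no edges, since $t$ is matched with a 0-handle.

Consider a cycle with no deep edges, $k$ long edges and $r$ short ones. If $k=0$ it is negative. Otherwise, define $\lambda\colon\R/n\Z\to\R$ by $\lambda(i)=i$ for $R/2\leq i\leq n+R/4$, and linearly on the remaining arc. This function is $4K$-Lipschitz. As a function of the position, it increases by at least $R$ along each long edge and changes by $O(1)$ along each short one. Hence $r\geq c_1kR$ for some fixed $c_1>0$. The value of $\varphi$ on the cycle is at most
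$$k\big(D+O(1)\big)-\delta c_1kR,$$
which is negative for large $R$.

Now $n$ is fixed, so the length of a simple cycle is bounded independently of $L$. For large $L$, every simple cycle that contains a deep edge is also negative. The matching is complete, and Theorem \ref{absorb} is proved. \qed

\section{The manifolds}\label{manifolds}

\subsection{Handles on a wall}
Suppose that a product $N\times[-1,1]$ is attached to the top of a 4-manifold along $N\times\{\pm1\}$. The $k$-handles of $N$ give $(k+1)$-handles with the same arrows among them, and all the other new arrows go to earlier handles. Descending matchings on the two parts thus combine to a descending matching. In particular, two-sidedness is preserved if $N$ is two-sided.

\begin{lemma}\label{wall}
Let $\varphi$ fiber a closed hyperbolic 3-manifold $\bar N$. Let $N\subset\bar N$ be a compact connected orientable submanifold whose boundary is non-empty and incompressible, with no component isotopic to a fiber. Then $N$ has a two-sided decomposition. The matching for $\varphi$ can be chosen to leave only 1-handles unmatched.
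\end{lemma}
\begin{proof}
By the general position theorem of Roussarie and Thurston \cite{Ro,Th}, we may assume that the restriction of the fibration to $\partial N$ is Morse and has only saddles, at distinct levels. The regular fibers of $N$ have no closed components, since otherwise $\partial N$ would lie in a product and consist of fibers. Passing a saddle cuts the fiber along an arc, or does the reverse.

An \emph{arc system} on a surface is a family of disjoint proper arcs that cuts it into discs. Any two arc systems are related by isotopies and by adding or removing arcs. We can therefore choose cyclically ordered regular fibers $F_i$, with arc systems $A_i$, that have the following properties. The region between $F_i$ and $F_{i+1}$ is a product $G_i\times I$, and $G_i$ has an arc system $A_i'$ containing $A_i$ and $A_{i+1}$. Each of $F_i$ and $F_{i+1}$ is obtained by cutting the corresponding end of the product along at most one further arc of $A_i'$.

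The discs $A_i'\times I$ decompose $G_i\times I$ into 0- and 1-handles. A thickened $F_i$ contributes a 1-handle for each disc of $F_i\setminus A_i$, and a 2-handle for each $a\in A_i$. Match this 2-handle with the 1-handle dual to $a\times I\subset G_i\times I$, over which it runs once. Its other arrows to matched 1-handles go to $G_{i-1}\times I$, so the matching is descending. Using $G_{i-1}\times I$ instead gives a descending matching for $-\varphi$.

In the first matching, every 0-handle of $G_i\times I$ is joined to one of $G_{i-1}\times I$ by a path of unmatched 1-handles that crosses $F_i$ downwards. So each component of the graph formed by the 0-handles and the unmatched 1-handles contains an embedded loop with $\varphi<0$. Match the 0-handles on this loop with their outgoing edges, and the other 0-handles along a forest directed towards the loop. The result is descending.
\end{proof}

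\subsection{The classes}
We use the following results. If a hyperbolic group is the fundamental group of a finite graph of groups with quasiconvex edge groups and virtually compact special vertex groups, then it is virtually compact special \cite[Theorem 13.3]{W}. A virtually compact special hyperbolic group is virtually RFRS \cite{A2}, and its quasiconvex subgroups are separable \cite{HW}.

If $\pi_1(Z)\leq\Gamma$, a finite-index subgroup $\Gamma'\leq\Gamma$ induces a finite cover of $Z$. We call its components the \emph{lifts} of $Z$.

\begin{lemma}\label{classes}
Let $\Gamma$ be a virtually compact special hyperbolic group. Consider finitely many circles and compact orientable aspherical 3-manifolds, whose fundamental groups are embedded in $\Gamma$ as quasiconvex subgroups. There are a finite-index subgroup $\Gamma'$ and a homomorphism $\varphi\colon\Gamma'\to\Z$ such that:
\begin{enumerate}
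\item $\varphi$ fibers all the lifts of the circles and of the closed manifolds;
\item all the lifts of the manifolds with boundary have two-sided decompositions.
\end{enumerate}
If the boundary is incompressible and not a sphere, the last assertion of Lemma \ref{wall} holds too.
\end{lemma}
\begin{proof}
Suppose first that no manifold has boundary. We may assume that $\Gamma$ is RFRS. Let $C$ be the direct sum of the chain complexes of the universal covers, induced to $\Q\Gamma$. It is $\ell^2$-acyclic \cite{LL}. By \cite[Theorem 5.2]{K}, there are a finite-index subgroup $\Gamma'$ and a non-empty symmetric open subset of $H^1(\Gamma';\R)$ on which the Novikov homology of $C$ vanishes. Let $\varphi$ be an integral multiple of a rational class in this set.

Over $\Q\Gamma'$, the complex $C$ splits into one summand for each lift $Z'$. The Novikov ring of $\pi_1(Z')$ is a direct summand of that of $\Gamma'$, as a $\Q\pi_1(Z')$-bimodule. So the Novikov homology of $Z'$ vanishes for $\pm\varphi$. By Sikorav's criterion (see \cite{K}), the restriction of $\varphi$ to $\pi_1(Z')$ is non-zero and has finitely generated kernel. By Stallings' theorem \cite{St} it fibers $Z'$.

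A manifold with boundary is obtained by attaching 1-handles to balls and to manifolds $N$ with incompressible boundary, so it suffices to treat the latter. Their groups are free factors, hence quasiconvex. Such an $N$ is atoroidal and its boundary components have genus at least 2. Cap each component with a compact hyperbolic manifold with connected totally geodesic boundary. The result $\bar N$ is closed, Haken and atoroidal, hence hyperbolic. The caps are acylindrical, so $\pi_1(N)$ is malnormal and quasiconvex in $\pi_1(\bar N)$, and no component of $\partial N$ is a virtual fiber.

By the combination theorem \cite{BF,KM}, the group $\Gamma*_{\pi_1(N)}\pi_1(\bar N)$ is hyperbolic, with quasiconvex edge and vertex groups. Since $\pi_1(\bar N)$ is virtually compact special \cite{A}, so is the amalgam. Repeat this for every $N$. Apply the first case to the resulting group, with the $\bar N$ added to the list, and restrict the subgroup and the class to $\Gamma$. Every lift of $N$ lies in a lift of $\bar N$ fibered by $\varphi$, and Lemma \ref{wall} applies.
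\end{proof}

\subsection{From a hierarchy to the criterion}
From now on $M$ may be disconnected and may have compact totally geodesic boundary. We suppose that it has a geodesic hierarchy and that its cusp sections are 3-tori.

Truncate the cusps far from the walls. Fiber each boundary 3-torus over a circle, with flat 2-tori of systole larger than $2\pi$ as fibers, and cone off each fiber. By \cite{FM} the resulting compact space $\bar M$ has a locally CAT$(\kappa)$ metric, with $\kappa<0$, that is unchanged outside the cusps. The same walls give a quasiconvex hierarchy of $\bar M$ that ends with trivial and infinite cyclic groups. So the fundamental group of each component of $\bar M$ is virtually compact special.

\begin{prop}\label{relative}
Suppose that $\bar M$ maps, by a local isometric embedding, to a compact connected locally CAT$(\kappa)$ space $\cX$ whose fundamental group $\Gamma$ is virtually compact special. Then there are a finite cover $\cX'$ and a class $\varphi\in H^1(\cX';\Z)$ such that the induced cover of the truncated $M$ has a complete matching for $\varphi$, and $\varphi$ fibers its boundary.
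\end{prop}
\begin{proof}
Let $X$ be the truncated $M$ with an external collar attached to $\partial M$. We regard the components of $\partial M$ as additional closed walls. The hierarchy cuts $X$ into balls and collars of $\partial X$. All the covers below are induced by covers of $\cX$, and we do not change the notation when passing to them.

\smallskip
\emph{Steps.} The wall subgroups are quasiconvex, hence separable. Given $\rho$, we can therefore pass to a regular finite cover in which any two lifts of the same wall to the universal cover are at distance more than $\rho$. We order the walls of this cover compatibly with the original order.

Every closed wall is met by some later wall. Postpone it until just before the first wall that meets it. The hierarchy is now a sequence of \emph{steps}, each of which cuts along a complex
$$J=N\cup B_1\cup\cdots\cup B_k,\qquad k\geq0.$$
Here $N$ is a wall with non-empty boundary, and the $B_j$ are the closed walls met first by $N$. They meet $N$ in some components of $\partial N$, which are closed totally geodesic surfaces.

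\smallskip
\emph{For large $\rho$, the group $\pi_1(J)$ embeds in $\Gamma$ as a quasiconvex subgroup.} This is a standard combination argument, compare \cite{Gi}. The universal cover $\widetilde J$ is a tree of copies of $\widetilde N$ and of the $\widetilde B_j$, glued along planes. Each copy maps onto a convex subset of $\widetilde\cX$. Let $T$ be the union of one $\widetilde N$ and of the adjacent $\widetilde B_j$.

These $\widetilde B_j$ are disjoint and uniformly separated in $\widetilde\cX$, so their pairwise coarse intersections are uniformly bounded. By cocompactness, the coarse intersection of $\widetilde N$ and $\widetilde B_j$ is uniformly close to their common plane. Join two points of $T$ by going along shortest segments to the respective planes, and along a segment in $\widetilde N$ in between. The two bounds show that this path is a uniform quasi-geodesic. So $T$ is quasi-isometrically embedded, with constants independent of the cover.

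Every geodesic of $\widetilde J$ of length less than $\rho$ lies in some $T$. For large $\rho$, the local-to-global principle shows that $\widetilde J\to\widetilde\cX$ is a quasi-isometric embedding. Since $\pi_1(J)$ is torsion-free, the claim follows.

\smallskip
\emph{Bent walls.} Take a regular neighbourhood of $J$ in the manifold obtained from the previous steps, and consider its frontier. The planes cut $\widetilde J$ into convex chambers, arranged in a tree, with three chambers around each plane. A component of the lifted frontier follows these chambers, and at each plane it passes to a different one. It therefore projects homeomorphically onto a convex subset of $\widetilde J$. So every component of the frontier is aspherical, and its fundamental group is a quasiconvex subgroup of $\Gamma$.

\smallskip
\emph{The decomposition.} Call a step \emph{free} if $\partial N\subset B_1\cup\cdots\cup B_k$. In that case $J$ is disjoint from all the previous walls, so we may perform the free steps first. Let $P$ be the union of the regular neighbourhoods of their complexes, and $W$ the closure of $X\setminus P$.

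A component of $P$ is built from a collar of its boundary by attaching first $N\times[-1,1]$ and then the $B_j\times[-1,1]$. Here $\partial N$ is totally geodesic, hence incompressible, and
$$\chi(J)=\chi(N)-\chi(\partial N)=-\tfrac12\chi(\partial N)>0.$$

We replace every non-free step with $k>0$ by two cuts. First we cut along those components of the frontier that contain a copy of $N$. They have non-empty boundary, because the step is not free. Then we cut along the products $S\times I$, where $S$ is a component of $N\cap B_j$, along which $N\times I$ is attached to $B_j\times I$.

These cuts produce the same manifold as the original step, together with some new components. One is $N\times I$, and there is a component $B_j\times I$ if $N$ meets both sides of $B_j$. If $N$ meets only one side, then $B_j\times I$ is merely a collar.

Reading the cuts backwards, we see that $W$ is built from balls, collars of $\partial X$, and products $N\times I$ and $B_j\times I$, by attaching products $N'\times[-1,1]$ along $N'\times\{\pm1\}$. Every $N'$ is aspherical, has \emph{non-empty boundary}, and has a quasiconvex subgroup of $\Gamma$ as its fundamental group.

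\smallskip
\emph{The classes.} Apply Lemma \ref{classes} to the $N'$, the original walls, the components of $\partial P$, and the core circles of the filled cusps. In the resulting cover, $\varphi$ fibers $\partial W$; for the 3-tori it suffices that $\varphi$ be non-zero.

The products $N\times I$ need no 3- or 4-handles, and the products $B_j\times I$ are two-sided. Since the $N'$ are two-sided, so is $W$. Lemma \ref{wall} and Example \ref{fibered} give a complete matching on $P$, with no 0-handles.

Finally, choose in each component of $\partial P$ a non-trivial loop with $\varphi=0$, and apply Lemma \ref{classes} to these circles. We get a further cover and a class $\psi$ that is non-zero on all their lifts. All the hypotheses of Theorem \ref{absorb} hold there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to a finite cover whose cusp sections are tori \cite{MRS}. The hierarchy lifts. Apply Proposition \ref{relative} with $\cX=\bar M$, and then Lemma \ref{cancel}.
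\end{proof}

\subsection{Manifolds assembled from pieces}\label{examples}
We prove Corollary \ref{pieces}. We first show that the manifolds from which pieces are cut are \emph{filled}: finitely many compact immersed totally geodesic hypersurfaces divide them into polytopes and cusp neighbourhoods. For a compact reflection group we use the mirrors.

An arithmetic lattice in dimension four is defined by a quadratic form $q$. If it is cocompact, every rational hyperplane has compact quotient. Otherwise $q\cong\langle1,-1\rangle\oplus q_3$ over $\Q$, with $q_3$ positive definite. By Hilbert reciprocity $q_3$ is anisotropic over some $\Q_p$, so it fails to represent some positive rational $m$. Then
$$q\cong\langle m\rangle\oplus\big(\langle-m\rangle\oplus q_3\big),$$
and the second summand is anisotropic. It defines a hyperplane with compact quotient. The commensurator is dense, so in both cases the hyperplanes with compact quotient are dense.

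Enclose each point of a compact fundamental domain of the truncated manifold in a bounded simplex formed by such hyperplanes. Finitely many simplices suffice. For each cusp, placed at infinity in the half-space model, add one hemisphere so large that its parabolic translates enclose the region below the truncating horosphere. The orbits of these hyperplanes divide $\Hy^4$ into bounded polytopes and, at each cusp, the region above a graph. So the manifold is filled.

Now let $M$ be assembled from pieces. We may suppose that it is orientable and that the gluing hypersurfaces are two-sided. Each piece $Q$ is filled by compact properly immersed hypersurfaces. We embed them in a cover of $M$, following Long \cite{Lo}.

Let $\widetilde N\subset\widetilde Q$ be a lift of one of them, with normal vector $v\in\R^{4,1}$. The elements $g\in\pi_1(Q)$ with $gv\neq v$ and $g\widetilde N\cap\widetilde N\neq\varnothing$ form finitely many double cosets of the stabiliser of $v$. The entries of $v$ and of the matrices in $\pi_1(M)$ generate a finitely generated ring, which is residually finite. Hence some congruence subgroup of $\pi_1(M)$ misses all these double cosets.

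In a suitable finite cover all the filling hypersurfaces are therefore embedded and two-sided. Cutting along the gluing hypersurfaces, and then along the filling ones, gives a geodesic hierarchy. Theorem \ref{main} applies. \qed

\subsection{Counting}
We prove Theorem \ref{count}. The idea of recording a graph in a pattern of incommensurable arithmetic pieces is due to Raimbault \cite{Ra} and Gelander -- Levit \cite{GL}.

\subsubsection{The blocks}
Let $q=\langle-\sqrt2,1,1,1\rangle$ over $\Q(\sqrt2)$ in the compact case, and $q=\langle-7,1,1,1\rangle$ over $\Q$ in the cusped case. Both forms are anisotropic. Choose three non-associate totally positive primes $a_1,a_2,a_3$, not dividing 14, modulo which $\det q$ is not a square. The form $q\oplus\langle a_i\rangle$ has Witt index 1 at $a_i$, and 2 at the other $a_j$. So the three forms define incommensurable lattices.

Take their principal congruence subgroups of a common, sufficiently divisible level. As in \cite{GPS}, we get three orientable manifolds that contain the same closed hypersurface, fixed in each by a reflection. Their cusp sections are tori, and by Section \ref{examples} their filling hypersurfaces are embedded and two-sided. Cutting along the common hypersurface gives manifolds $Q_1,Q_2,Q_3$, with the same boundary and with geodesic hierarchies. In the cusped case all their components have cusps, because of the reflection.

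Glue $\bar Q_1,\bar Q_2,\bar Q_3$ along their common boundary. The resulting branched space $\cX$ is locally CAT$(\kappa)$ and has a quasiconvex hierarchy. Apply Proposition \ref{relative} to each of its components. We obtain finite covers $Q_i'$ of the $Q_i$, with the same boundary and the same class on it. By Lemma \ref{cancel} they carry perfect circle-valued Morse functions that agree on the boundary. After a further cover of $\cX$, provided by separability, every component of every $Q_i'$ has at least three boundary components.

If we glue such components along copies of the same boundary component, the functions match. They can be smoothed without creating critical points, because they remain fibrations on nearby parallel hypersurfaces.

\subsubsection{The family}
Let $\mathcal G$ be the dual graph of the decomposition $Q_1'\cup Q_2'$. Each of its components has rank at least 2. So there are at least $(n-1)!$ non-isomorphic coverings of $\mathcal G$ of degree $n$ that are connected over each component.

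Each covering induces a cover of $Q_1'\cup Q_2'$. Remove from it one copy of each component of $Q_2'$, and glue $Q_3'$ in their place. We get a hyperbolic manifold of volume $O(n)$ with a perfect circle-valued Morse function. Each of its components contains a component of $Q_3'$, so it has at most $k$ components, with $k$ independent of $n$. Give the colour $i$ to the pieces that come from $Q_i'$. Adjacent pieces have distinct colours.

Every isometry between finite covers of such manifolds preserves the colours. Indeed, suppose that the interiors of two pieces overlap in a common cover, and let $C$ be the closure of a component of the overlap. The convex set $\widetilde C$ has no faces of codimension more than 2, and $C$ has finite volume. So $\widetilde C$ is the convex hull of the limit set of $\pi_1(C)$. It has non-empty interior, so $\pi_1(C)$ is Zariski dense. Arithmetic lattices with a common Zariski dense subgroup are commensurable \cite[1.6]{GPS}, so the two colours agree.

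In particular, the isometry type determines the coloured dual graph. This in turn determines the covering of $\mathcal G$ up to $e^{O(n)}$ choices. The connected components of our manifolds therefore include at least
$$\big((n-1)!\,e^{-O(n)}\big)^{1/k}$$
isometry types.

Commensurable ones have the same coloured universal cover. They thus cover the same orbifold $\Hy^4/\Lambda$, where $\Lambda$ is the discrete symmetry group of the colouring. The universal covers of the components of $Q_3'$ have discrete isometry groups, so the volume of colour 3 in this orbifold is bounded below independently of $n$. In our manifolds it is at most the volume of $Q_3'$. The degrees of the coverings are therefore uniformly bounded.

It follows that $\Lambda$ has $O(n)$ generators, and hence only $e^{O(n)}$ subgroups of bounded index. So each commensurability class contains at most $e^{O(n)}$ of our manifolds, and there are at least $n^{c'n}$ classes for some $c'>0$. Taking $n$ proportional to $V$ proves Theorem \ref{count}. \qed

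\section{Related results and open questions}\label{questions}

We have not answered Question \ref{q} in full. A positive answer would imply that every finite-volume hyperbolic 4-manifold has a finite cover with $b_1>0$. A natural intermediate step is the following, see also \cite{K2}.

\begin{quest}
Does Theorem \ref{main} hold for every finite-volume hyperbolic 4-manifold whose fundamental group is virtually RFRS?
\end{quest}

The hierarchy provides two things that we do not know how to extract from the group alone. It confines the cancellation of the 3-handles to 3-manifolds, where algebraic fibering is geometric. It also provides the submanifold $P$, with fibered boundary and $\chi(P)>0$.

Our walls are compact, so that their groups survive in a hyperbolic filling of the cusps. Gluings along cusped hypersurfaces are therefore not covered in general.

\begin{quest}
Does Theorem \ref{main} hold for hierarchies whose walls only have finite volume?
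\end{quest}

\end{document}
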